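\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{question}[defn]{Question}
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{coro}[defn]{Corollary}

\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbt}{\mathbb{T}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\cals}{\mathcal{S}}

\title{Return time sets and interpolation for distal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable infinite group with an effective distal action, for instance an abelian or a residually finite group. We prove that every bounded function on a set $C\subset G$ can be read off an orbit of a minimal distal system if and only if $C$ contains no broken IP-set. This is a converse to Furstenberg's IP$^*$-recurrence theorem, and a version for distal extensions holds for every countable infinite group. We deduce that a countable group with an infinite minimal equicontinuous system has minimal distal systems of every countable order. We also show that a set of integers all of whose translates are IP$^*$ need not contain a return time set of any distal point.
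\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a countable infinite discrete group with identity $e$, and a \emph{$G$-system} is a compact metric space $(X,d)$ on which $G$ acts by homeomorphisms. For $x\in X$ and $U\subset X$ put
\[
N(x,U)=\{g\in G\colon gx\in U\}.
\]
When $U$ is a neighborhood of $x$, we call this a \emph{return time set} of $x$. Points $x,x'$ are \emph{proximal} if $\inf_g d(gx,gx')=0$. A point is \emph{distal} if it is proximal to no other point of its orbit closure, and a system is \emph{distal} if no two distinct points of it are proximal.

For a finite or infinite sequence $(g_n)$ in $G$, let $FP(g_n)$ be the set of products $g_{n_1}\cdots g_{n_j}$ with $j\ge1$ and $n_1<\dots<n_j$. An \emph{IP-set} is a set containing an infinite set of this form, and an \emph{IP$^*$-set} is a set that meets every IP-set. The following theorem is due to Furstenberg \cite[Theorem 9.11]{F81}; see \cite{AF94,EEN01} for general actions.

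\begin{thm}\label{thm:Fur}
For a point $x$ of a $G$-system the following are equivalent:
\begin{enumerate}
\item $x$ is distal;
\item $x$ is product recurrent, that is, $(x,y)$ is recurrent for every recurrent point $y$ of every $G$-system;
\item every return time set of $x$ is an IP$^*$-set.
\end{enumerate}
\end{thm}

For several other kinds of recurrence one also knows the converse, namely which sets contain return time sets. For recurrent points these are the IP-sets \cite[Theorem 2.17]{F81}. Li, Liang and Yang \cite{LLY} showed that for piecewise syndetic recurrent points they are the quasi-central sets. More generally they proved, for a large class of families $\calf$, that a set $A\ni e$ contains a return time set of a point with all return time sets in $\calf$ if and only if
\begin{equation}\label{eq:star}
\begin{gathered}
\text{there are sets } A\supset F_1\supset F_2\supset\cdots \text{ in }\calf\text{ such that}\\
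\text{for all } n \text{ and } f\in F_n \text{ there is } m \text{ with } fF_m\subset F_n .
\end{gathered}
\end{equation}
Glasscock and Le \cite{GL} obtained the corresponding result for minimal points and syndetic subsets of $\bbn$; see \cite{LY} for countable groups.

For distal points, Theorem~\ref{thm:Fur} gives an obstruction: a distal orbit has to come back along every IP-set. We study to what extent this is the only obstruction. Call $C\subset G$ an \emph{interpolation set for distal systems} if for every bounded $\phi\colon C\to\bbr$ there are a minimal distal $G$-system $X$, a point $x\in X$ and a continuous function $\varphi$ on $X$ with $\varphi(cx)=\phi(c)$ for all $c\in C$. These are the sets of times at which a distal orbit can be prescribed at will.

\begin{question}\label{q:1}
Which subsets of $G$ are interpolation sets for distal systems?
\end{question}

\begin{question}\label{q:2}
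Does \eqref{eq:star}, with $\calf$ the family of IP$^*$-sets, imply that $A$ contains a return time set of a distal point?
\end{question}

Interpolation problems of this kind come from harmonic analysis, where the interpolation sets for equicontinuous systems are called $I_0$-sets. Glasner and Weiss \cite{GW83} introduced them into topological dynamics. They proved that the interpolation sets for the algebra generated by the minimal functions on $\bbz$ are the sets that are not piecewise syndetic. Koutsogiannis, Le, Moreira, Pavlov and Richter \cite{KLMPR} gave characterizations for totally minimal, mixing, strictly ergodic and zero entropy systems. We know of no earlier characterization for distal systems, even when $G=\bbz$.

We say that $C$ \emph{contains a broken IP-set} if there are sequences $(g_n)$ and $(b_k)$ in $G$ such that $FP(g_n)$ is infinite and
\[
FP(g_1,\dots,g_k)\,b_k\subset C\qquad\text{for every }k .
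\]
Otherwise $C$ is \emph{scattered}. Blokh and Fieldsteel \cite{BF02} showed that a subset of $\bbn$ contains a broken IP-set exactly when it forces recurrence. Scattered sets were introduced in coarse geometry by Banakh, Protasov and Slobodianiuk \cite{BPS15}. Let $\beta G$ be the Stone-\v{C}ech compactification of $G$ and $G^*=\beta G\setminus G$. An ultrafilter $q$ is \emph{recurrent} if $pq=q$ for some idempotent $p\in G^*$. Our main result answers Question~\ref{q:1}.

\begin{thm}\label{thm:main}
Suppose that $G$ acts effectively on some distal system. For $C\subset G$ the following are equivalent:
\begin{enumerate}
\item $C$ is an interpolation set for distal systems;
\item whenever $C$ is the disjoint union of $C_0$ and $C_1$, there are a minimal distal $G$-system $X$, a point $x\in X$ and open sets $U_0,U_1$ with disjoint closures such that $C_0\subset N(x,U_0)$ and $C_1\subset N(x,U_1)$;
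\item $C$ is scattered;
\item the closure of $C$ in $\beta G$ contains no recurrent ultrafilter.
\end{enumerate}
\end{thm}

The hypothesis holds for all abelian and all residually finite groups. It says exactly that two-point sets are interpolation sets, so it cannot be weakened. For an arbitrary countable infinite group we prove the same characterization for distal extensions of any free minimal system (Theorem~\ref{thm:relative}).

By (4), the union of two interpolation sets for distal systems is again one, which is false for $I_0$-sets. Condition (4) also says that the closure of $C$ misses the smallest closed ideal of $\beta G$ containing the idempotents of $G^*$ (compare \cite{PP17}). So this ideal plays the role for distal systems that the closure of the smallest ideal of $\beta G$ plays for minimal ones in \cite{GW83} and \cite{LLY}.

As a first application, we show that mild mixing is the same as strong mixing along the return times of a distal orbit (Corollary~\ref{cor:mild}). The second application concerns the \emph{order} of a minimal distal system or extension, that is, the height of its Furstenberg tower \cite{F63}. Beleznay and Foreman \cite{BF95} proved that every countable ordinal is the order of a minimal distal $\bbz$-system. We settle the question for all countable groups.

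\begin{thm}\label{thm:order}
Let $\alpha$ be a countable ordinal.
\begin{enumerate}
\item Every free minimal $G$-system has a minimal distal extension of order exactly $\alpha$.
\item If $G$ has an infinite minimal equicontinuous system, then it has a minimal distal system of order exactly $\alpha$. If it has none, then every minimal distal $G$-system is finite.
\end{enumerate}
\end{thm}

This applies, for example, to $SL_3(\bbz)$. The measure-theoretic situation is the opposite: by a theorem of Chifan and Peterson, ergodic distal actions of groups with property (T) have discrete spectrum (see \cite{IT21}).

Finally, we answer Question~\ref{q:2} negatively.

\begin{thm}\label{thm:counter}
There is a set $A\subset\bbz$ with $0\in A$ such that every translate of $A$ is an IP$^*$-set, but $A$ contains no return time set of any distal point of any $\bbz$-system. This set satisfies \eqref{eq:star} for the family of IP$^*$-sets.
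\end{thm}

A question of Host, Kra and Maass \cite{HKM16}, answered negatively in \cite{KLMPR}, asked whether a set along which all points of distal systems return must be an IP-set. Theorem~\ref{thm:counter} shows that such a set need not even contain a translate of an IP-set. By Theorem~\ref{thm:main}, if it omits $0$, it must contain a broken IP-set.

In Section~\ref{sec:scattered} we attach an ordinal rank to each scattered set. In Section~\ref{sec:interp} we prove Theorem~\ref{thm:main} by transfinite induction on this rank. Theorems~\ref{thm:order} and~\ref{thm:counter} are proved in Sections~\ref{sec:order} and~\ref{sec:point}.

\section{Scattered subsets of a countable infinite group}\label{sec:scattered}

We use the following standard facts about $\beta G$; see \cite{HS12,A88}. The product is defined by: $A\in pq$ if and only if $\{g\colon g^{-1}A\in q\}\in p$. The map $p\mapsto pq$ is continuous, $G^*$ is an ideal, and every IP-set belongs to an idempotent of $G^*$. The closure of $C\subset G$ is $\overline C=\{q\colon C\in q\}$. On a $G$-system, $px=\lim_{g\to p}gx$ satisfies $p(qx)=(pq)x$. If $p$ is idempotent, then $x$ and $px$ are proximal. A point has a minimal orbit closure if and only if it is fixed by a minimal idempotent.

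Fix a proper length function on $G$, that is, a map $g\mapsto|g|\in\{0,1,2,\dots\}$ that vanishes only at $e$, satisfies $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$, and has finite balls $B_r=\{g\colon|g|\le r\}$. One is obtained from the word metric in which the $n$-th element of $G$ has weight $n$. For $C\subset G$ and integers $r,R\ge0$ put
\[
\partial_{r,R}C=\bigcup_{r<|g|\le R}\bigl(C\cap g^{-1}C\bigr).
\]
This is the set of $c\in C$ for which some $c'\in C$ satisfies $r<|c'c^{-1}|\le R$.

\begin{defn}
Let $\calr_0=\{\emptyset\}$. For a countable ordinal $\alpha>0$, let $C\in\calr_\alpha$ if there is $r$ such that $\partial_{r,R}C\in\bigcup_{\beta<\alpha}\calr_\beta$ for every $R$. We say that $C$ \emph{has a rank} if it belongs to $\calr=\bigcup_\alpha\calr_\alpha$.
\end{defn}

Finite sets lie in $\calr_1$, and sets of integers whose gaps tend to infinity lie in $\calr_2$. The definition is a variant of the thin completion of \cite{BL11} and of the asymptotically isolated balls of \cite{BPS15}. The results of this section are essentially contained in those papers; we include the short proofs.

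\begin{lem}\label{lem:rank}
\begin{enumerate}
\item If $C\in\calr_\alpha$, then all subsets of $C$ and all the sets $B_sC$ belong to $\calr_\alpha$.
\item The family $\calr$ is closed under finite unions.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows by induction on $\alpha$, because $\partial_{r,R}$ is monotone and
\[
\partial_{r+2s,R}(B_sC)\subset B_s\,\partial_{r,R+2s}C .
\]

(2) We show by induction on $\alpha$ that $A\cup C\in\calr$ for all $A\in\calr$ and $C\in\calr_\alpha$. This is trivial for $\alpha=0$. For $\alpha>0$ choose $r$ for $C$ as in the definition. For each $R$,
\[
\partial_{r,R}(A\cup C)\subset B_RA\,\cup\,\partial_{r,R}C .
\]
The right-hand side lies in $\calr$ by (1) and the induction hypothesis. There are only countably many $R$, so $A\cup C\in\calr$.
\end{proof}

\begin{prop}\label{prop:scattered}
\begin{enumerate}
\item Every scattered set has a rank.
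\item If $\overline C$ contains no recurrent ultrafilter, then $C$ is scattered.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $C\notin\calr$. For every $r$ there is $R$ with $\partial_{r,R}C\notin\calr$. By Lemma~\ref{lem:rank}(2) there is then $g$ with $|g|>r$ and $C\cap g^{-1}C\notin\calr$. Starting with $C_0=C$, we can therefore choose $g_k$ with $|g_k|>k$ such that
\[
C_k=C_{k-1}\cap g_k^{-1}C_{k-1}\notin\calr .
\]
In particular there is $b_k\in C_k$, and $FP(g_1,\dots,g_k)b_k\subset C$. So $C$ is not scattered.

(2) Suppose that $FP(g_n)$ is infinite and $FP(g_1,\dots,g_k)b_k\subset C$ for all $k$. Let $q$ be a cluster point of $(b_k)$ in $\beta G$. Then $gq\in\overline C$ for all $g\in FP(g_n)$. If $p\in G^*$ is an idempotent with $FP(g_n)\in p$, then $pq\in\overline C$, and $pq$ is recurrent.
\end{proof}

\section{Interpolation by distal extensions}\label{sec:interp}

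A factor map $\pi\colon X\to Y$ is a \emph{distal extension} if no two distinct points in one fiber are proximal. A composition of distal extensions is distal. If $Y$ is minimal, then every orbit closure in $X$ is minimal. Indeed, given $x$, choose a minimal idempotent $p$ fixing $\pi(x)$; then $px$ is proximal to $x$ and in the same fiber, so $px=x$.

In this section we fix a minimal $G$-system $Y$ that is \emph{free}, meaning that $gz\ne z$ for all $z\in Y$ and $g\ne e$. Every countable group has such a system. We also fix $y\in Y$. Let $\cala$ be the set of all functions $g\mapsto\varphi(gx)$, where $\pi\colon X\to Y$ is a minimal distal extension, $\pi(x)=y$, and $\varphi\colon X\to\mathbb C$ is continuous. Let $\bbt$ be the unit circle.

\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item The set $\cala$ is closed under uniform limits, under the translations $f\mapsto f(s\,\cdot)$, and under applying a continuous function to finitely many of its members.
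\item Let $F\colon G\to\bbt$. If $h\mapsto F(sh)/F(h)$ belongs to $\cala$ for every $s\in G$, then $F\in\cala$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_n\in X_n$ be points above $y$ in countably many distal extensions of $Y$. The orbit closure of $(x_n)$ in $\prod_nX_n$ is a minimal distal extension of $Y$. Hence countably many members of $\cala$ can be realized on one extension and along one dense orbit. This gives (1).

For (2), choose a minimal distal extension $X$, a point $x$ above $y$, and continuous functions $\sigma_s$ on $X$ with $\sigma_s(hx)=F(sh)/F(h)$. On the orbit of $x$, and hence everywhere, we have $|\sigma_s|=1$ and $\sigma_{st}(z)=\sigma_s(tz)\sigma_t(z)$. So
\[
s(z,\zeta)=(sz,\sigma_s(z)\zeta)
\]
defines an action on $X\times\bbt$, which is a distal extension of $X$. Since $g(x,F(e))=(gx,F(g))$, we get $F\in\cala$.
\end{proof}

Call $C$ an \emph{$\cala$-set} if every bounded real function on $C$ extends to a member of $\cala$. By Lemma~\ref{lem:algebra}(1), a function with values in $[0,1]$ then has an extension with values in $[0,1]$.

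The next lemma is the heart of the proof. Summing almost invariant functions to obtain a continuous cocycle is an idea that goes back to Furstenberg \cite{F61}. We produce these functions by the McShane formula for Lipschitz extensions rather than by averaging, so no amenability is needed.

\begin{lem}\label{lem:step}
If $B_s\,\partial_{0,R}C$ is an $\cala$-set for all $s$ and $R$, then $C$ is an $\cala$-set.
\end{lem}

\begin{proof}
We may assume that $C$ has at least two elements. It suffices to extend a function $\phi\colon C\to[0,\frac12]$. Put $C_k=\partial_{0,2^{k+2}}C$ for $k\ge0$. These sets increase, and their union is $C$. We construct $\psi_0,\psi_1,\ldots\in\cala$ with values in $[0,1]$ such that
\begin{enumerate}
\item[(a)] $\psi_0+\dots+\psi_k\equiv\phi\pmod 1$ on $C_k$;
\item[(b)] $\psi_k=0$ on $C_{k-1}$ if $k\ge1$;
\item[(c)] $|\psi_k(th)-\psi_k(h)|\le2^{-k}|t|$ for all $t,h\in G$ if $k\ge1$.
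\end{enumerate}

Since $C_0$ is an $\cala$-set, we can take $\psi_0=\phi$ on $C_0$. Let $k\ge1$ and suppose that $\psi_0,\dots,\psi_{k-1}$ have been chosen. For $c\in C_k$ let $\eta(c)\in[0,1)$ be the fractional part of
\[
\phi(c)-\psi_0(c)-\dots-\psi_{k-1}(c).
\]
By (a), $\eta=0$ on $C_{k-1}$. Suppose that $c\ne c'$ are in $C_k$ and that $B_{2^k}c$ meets $B_{2^k}c'$. Then $|c'c^{-1}|\le2^{k+1}$, so $c,c'\in C_{k-1}$ and $\eta(c)=\eta(c')=0$. Hence the rule $sc\mapsto\eta(c)$, for $s\in B_{2^k}$ and $c\in C_k$, gives a well-defined function on $B_{2^k}C_k$. By hypothesis it extends to some $u\in\cala$ with values in $[0,1]$. Define
\[
\psi_k(h)=\min_{s\in G}\bigl(u(sh)+2^{-k}|s|\bigr).
\]
The term with $s=e$ is at most $1$, and the terms with $|s|>2^k$ exceed $1$. So $0\le\psi_k\le1$, and the minimum may be taken over the finite set $B_{2^k}$. Thus $\psi_k\in\cala$ by Lemma~\ref{lem:algebra}(1). For $c\in C_k$ the function $u$ equals $\eta(c)$ on $B_{2^k}c$, so $\psi_k(c)=\eta(c)$. This gives (a) and (b). Finally, the substitution $s'=st$ yields
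\[
\psi_k(th)=\min_{s'\in G}\bigl(u(s'h)+2^{-k}|s't^{-1}|\bigr),
\]
and (c) follows because $|s't^{-1}|$ and $|s'|$ differ by at most $|t|$.

By (b), at each point of $C$ only finitely many $\psi_k$ are nonzero. Together with (c), this shows that $\Psi=\sum_k\psi_k$ converges at every point of $G$. By (a), $\Psi\equiv\phi\pmod1$ on $C$. For fixed $s$, (c) shows that the series
\[
\Psi(sh)-\Psi(h)=\sum_k\bigl(\psi_k(sh)-\psi_k(h)\bigr)
\]
converges uniformly in $h$, so its sum belongs to $\cala$. By Lemma~\ref{lem:algebra}(2), $F=e^{2\pi i\Psi}\in\cala$. Then $\frac1{2\pi}\arccos(\operatorname{Re}F)$ belongs to $\cala$ and equals $\phi$ on $C$.
\end{proof}

\begin{thm}\label{thm:relative}
Let $G$ be any countable infinite group, and let $Y$, $y$ and $\cala$ be as above. For $C\subset G$ the following are equivalent:
\begin{enumerate}
\item $C$ is scattered;
\item $C$ has a rank;
\item every bounded real function on $C$ extends to a member of $\cala$;
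\item every function $C\to\{0,1\}$ extends to a member of $\cala$;
\item $\overline C$ contains no recurrent ultrafilter.
\end{enumerate}
\end{thm}

\begin{proof}
The implications (5)$\Rightarrow$(1)$\Rightarrow$(2) are Proposition~\ref{prop:scattered}, and (3)$\Rightarrow$(4) is trivial.

(2)$\Rightarrow$(3). We prove by induction on $\alpha$ that every $C\in\calr_\alpha$ is an $\cala$-set. The case $\alpha=0$ is trivial. Let $\alpha>0$, and choose $r$ with $\partial_{r,R}C\in\bigcup_{\beta<\alpha}\calr_\beta$ for all $R$.

Since $Y$ is free and compact, it has a finite open cover $V_1,\dots,V_n$ such that $sV_i\cap V_i=\emptyset$ whenever $0<|s|\le r$. Let $\chi_1,\dots,\chi_n$ be a partition of unity subordinate to this cover, and put
\[
C^i=\{c\in C\colon cy\in V_i\}.
\]
Distinct $c,c'\in C^i$ satisfy $|c'c^{-1}|>r$, so $\partial_{0,R}C^i\subset\partial_{r,R}C$. By Lemma~\ref{lem:rank}(1) and the induction hypothesis, all the sets $B_s\,\partial_{0,R}C^i$ are $\cala$-sets. By Lemma~\ref{lem:step}, so is $C^i$. Given a bounded $\phi\colon C\to\bbr$, choose $f_i\in\cala$ with $f_i=\phi$ on $C^i$. Then $g\mapsto\sum_i\chi_i(gy)f_i(g)$ belongs to $\cala$ and extends $\phi$.

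(4)$\Rightarrow$(5). Suppose that $q=pq\in\overline C$ for an idempotent $p\in G^*$. Then $q\in G^*$, and the set
\[
D=\{g\ne e\colon gq\in\overline C\}
\]
belongs to $p$. Put $D_k=D\cap B_k$. For each $k\ge1$ the set
\[
\{b\in C\colon D_kb\subset C\text{ and }d(by,qy)<1/k\}
\]
belongs to $q$, so it is infinite. We can therefore pick $b_k$ from it in such a way that the finite sets $(D_k\cup\{e\})b_k$ are pairwise disjoint. Let $\phi$ be $1$ at the points $b_k$ and $0$ on the rest of $C$.

By (4) there are a distal extension $\pi\colon X\to Y$, a point $x$ above $y$ and a continuous $\varphi$ with $\varphi(cx)=\phi(c)$ on $C$. Let $z$ be a limit point of the sequence $(b_kx)$. Then $\pi(z)=qy$ and $\varphi(z)=1$. For $g\in D$ and $k\ge|g|$ we have $gb_k\in C$ and $\phi(gb_k)=0$. Hence $\varphi(gz)=0$ for all $g\in D$, and so $\varphi(pz)=0$. But $pz$ is proximal to $z$, and $\pi(pz)=pqy=\pi(z)$. Thus $pz=z$, a contradiction.
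\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first find a free minimal distal $G$-system. Let $E$ be the enveloping semigroup of a distal system on which $G$ acts effectively. By Ellis' theorem (see \cite{A88}), $E$ is a group containing $G$, and left multiplication makes it a minimal distal flow, possibly non-metrizable. This action is free. By compactness, for each $g\ne e$ there are finitely many continuous functions on $E$ such that, for every $\xi\in E$, one of them separates $\xi$ from $g\xi$. These countably many functions and their translates define a free metrizable factor $Y$ of $E$. It is minimal and distal.

Fix $y\in Y$. Every distal extension of $Y$ is a distal system. Conversely, if $x$ is a point of a distal system, then the orbit closure of $(x,y)$ is a minimal distal extension of $Y$. So $\cala$ consists of all functions $g\mapsto\varphi(gx)$ arising from minimal distal systems. By Urysohn's lemma, condition (2) of Theorem~\ref{thm:main} is condition (4) of Theorem~\ref{thm:relative}. The theorem follows.
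\end{proof}

\begin{coro}\label{cor:avoid}
Let $Y$ be a free minimal $G$-system, $y\in Y$, and let $C$ have a rank. Then there are a minimal distal extension $X$ of $Y$, a point $x$ above $y$ and a neighborhood $U$ of $x$ such that $N(x,U)\cap C\subset\{e\}$.
\end{coro}

\begin{proof}
The set $C\cup\{e\}$ has a rank by Lemma~\ref{lem:rank}. Interpolate on it the indicator function of $\{e\}$.
\end{proof}

Recall that a probability-preserving action on a standard space $(Z,\nu)$ is \emph{mildly mixing} if $\lim_{g\to p}\nu(A\cap gB)=\nu(A)\nu(B)$ for all measurable $A,B$ and all idempotents $p\in G^*$; see \cite[Chapter 9]{F81}.

\begin{coro}\label{cor:mild}
Suppose that $G$ acts effectively on some distal system. An action on $(Z,\nu)$ is mildly mixing if and only if there is a point $x$ of a minimal distal $G$-system such that
\[
\nu(A\cap g_nB)\to\nu(A)\nu(B)
\]
for all measurable $A,B$ and all sequences with $|g_n|\to\infty$ and $g_nx\to x$.
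\end{coro}

\begin{proof}
Let $g\mapsto W_g$ be the Koopman representation, and let $W_q$ be the weak limit of $W_g$ along $q\in\beta G$. Then $W_{pq}=W_pW_q$. Suppose that the action is mildly mixing. Then $W_p$ is the projection $P$ onto the constants for every idempotent $p\in G^*$. Hence $W_q=P$ for every recurrent $q$. By Theorem~\ref{thm:relative}, each set
\[
\{g\colon|\nu(A\cap gB)-\nu(A)\nu(B)|\ge1/k\}
\]
has a rank. Let $A,B$ range over a countable dense family and $k$ over $\bbn$. Apply Corollary~\ref{cor:avoid} to each of these sets, with $Y$ distal. The resulting points form a point $x$ of the product system, and its orbit closure is as required.

Conversely, let $p\in G^*$ be idempotent and let $A,B$ be given. Since $px=x$, there is a sequence with $|g_n|\to\infty$ and $g_nx\to x$ along which $\nu(A\cap g_nB)$ tends to its limit along $p$. So that limit is $\nu(A)\nu(B)$.
\end{proof}

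\section{Return time sets and the order of a distal system}\label{sec:order}

An extension $X\to X'$ is \emph{equicontinuous} if for every $\varepsilon>0$ there is $\delta>0$ such that any $z,z'$ in one fiber with $d(z,z')<\delta$ satisfy $d(gz,gz')\le\varepsilon$ for all $g\in G$. Let $X\to Y$ be a distal extension of minimal systems. Put $X_0=Y$, let $X_{\beta+1}$ be the largest equicontinuous extension of $X_\beta$ intermediate between $X$ and $X_\beta$, and take inverse limits at limit ordinals. By the Furstenberg structure theorem (\cite{F63}, see also \cite{A88}), $X_\gamma=X$ for some countable $\gamma$. The least such $\gamma$ is the \emph{order} of the extension, and it is the order of $X$ when $Y$ is a point. The tower of $X_\beta\to Y$ is an initial segment of that of $X\to Y$, so $X_\beta\to Y$ has order $\beta$ for every $\beta\le\gamma$.

We shall exhibit scattered sets along which all systems of order at most $\alpha$ have to return. They come from the Schreier families of Alspach and Argyros \cite{AA92}. For finite sets $\omega,\omega'\subset\bbn$ write $\omega<\omega'$ if $\max\omega<\min\omega'$. For each countable limit ordinal $\lambda$ fix a sequence $\lambda_n\uparrow\lambda$. Each family $\cals_\alpha$ contains $\emptyset$, and its nonempty members are as follows:
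\begin{itemize}
\item for $\cals_0$, the singletons;
\item for $\cals_{\beta+1}$, the unions $\omega_1\cup\dots\cup\omega_n$ of nonempty sets $\omega_1<\dots<\omega_n$ in $\cals_\beta$ with $n\le\min\omega_1$;
\item for $\cals_\lambda$, the sets $\omega$ that belong to $\cals_{\lambda_n}$ for some $n\le\min\omega$.
\end{itemize}
Each $\cals_\alpha$ is closed under taking subsets, and no infinite set has all its finite initial segments in $\cals_\alpha$ \cite{AA92}.

Given a sequence $(a_k)$ in $G$ and $\omega=\{i_1<\dots<i_j\}$, write $a_\omega=a_{i_1}\cdots a_{i_j}$, with $a_\emptyset=e$. For a family $\cals$ of finite sets put $C(\cals)=\{a_\omega\colon\omega\in\cals\}$.

The first lemma is an ordinal refinement of IP$^*$-recurrence. For a related result on finite IP-sets and nilsystems, see Bergelson and Leibman \cite{BL18}.

\begin{lem}\label{lem:return}
Let $Y$ be minimal, $y\in Y$, and suppose that $a_ky\to y$. Let $X\to Y$ be a minimal distal extension of order at most $\alpha$, and let $x$ lie above $y$. Then for every neighborhood $U$ of $x$ and every $m$ there is a nonempty $\omega\in\cals_\alpha$ with $\min\omega\ge m$ and $a_\omega x\in U$.
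\end{lem}

\begin{proof}
We use induction on $\alpha$, noting that $X=X_\alpha$. If $\alpha=0$, take $\omega=\{k\}$ with $k$ large. If $\alpha$ is a limit, then for some $n$ the set $U$ contains the preimage of a neighborhood of the image of $x$ in $X_{\alpha_n}$. Apply the induction hypothesis to $X_{\alpha_n}$, with $\max(m,n)$ in place of $m$.

Let $\alpha=\beta+1$, and let $x'$ be the image of $x$ in $X_\beta$. By the induction hypothesis the decreasing sets
\[
\{a_\omega\colon\emptyset\ne\omega\in\cals_\beta,\ \min\omega\ge k,\ d(a_\omega x',x')<1/k\},\qquad k\in\bbn,
\]
are nonempty. Let $q\in\beta G$ contain all of them. Then $qx'=x'$, so all the points $q^ix$ lie above $x'$.

Choose $\varepsilon$ so that $U$ contains the closed $\varepsilon$-ball about $x$, and let $\delta$ be given by the equicontinuity of $X\to X_\beta$. By compactness there are $i,n\ge1$ with $d(q^ix,q^{i+n}x)<\delta$. The pair $(x,q^nx)$ lies in the distal extension $X\times_YX$ of $Y$, so its orbit closure is minimal. Hence there is $p\in\beta G$ with $pq^i(x,q^nx)=(x,q^nx)$. It follows that
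\[
d(x,q^nx)=d(pq^ix,pq^{i+n}x)\le\varepsilon,
\]
and so $N(x,U)\in q^n$ (we may take $U$ open).

By the definition of the product in $\beta G$, the ultrafilter $q^n$ also contains the set of all $a_{\omega_1}\cdots a_{\omega_n}$, where $\omega_1<\dots<\omega_n$ are nonempty members of $\cals_\beta$ and $\min\omega_1\ge\max(m,n)$. This set therefore meets $N(x,U)$. The corresponding $\omega=\omega_1\cup\dots\cup\omega_n$ belongs to $\cals_{\beta+1}$.
\end{proof}

\begin{lem}\label{lem:schreier}
Suppose that $|a_k|\ge k+2\sum_{i<k}|a_i|$ for all $k$. Then $a_\omega\ne e$ for $\omega\ne\emptyset$, and $C(\cals_\alpha)$ has a rank for every countable $\alpha$.
\end{lem}

\begin{proof}
Let $\omega\ne\omega'$, and let $m$ be the largest element of their symmetric difference. In $a_{\omega'}a_\omega^{-1}$ the letters with index greater than $m$ cancel, so
\begin{equation}\label{eq:growth}
|a_{\omega'}a_\omega^{-1}|\ge|a_m|-2\sum_{i<m}|a_i|\ge m .
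\end{equation}
Taking $\omega'=\emptyset$ gives the first assertion.

For a family $\cals$ closed under subsets, put
\[
\cals^m=\{\tau\subset(m,\infty)\colon\{m\}\cup\tau\in\cals\}.
\]
This family is again closed under subsets. If $\omega\ne\omega'$ are in $\cals$ and $|a_{\omega'}a_\omega^{-1}|\le R$, then $m\le R$ by \eqref{eq:growth}, and the common part of $\omega$ and $\omega'$ above $m$ belongs to $\cals^m$. Hence
\[
\partial_{0,R}C(\cals)\subset\bigcup_{m\le R}B_s\,C(\cals^m),\qquad s=\sum_{i\le R}|a_i| .
\]
By Lemma~\ref{lem:rank}, if $C(\cals)$ has no rank, then some $C(\cals^m)$ has no rank, and in particular $\cals^m$ is nonempty. If $C(\cals_\alpha)$ had no rank, iterating this step would give $m_1<m_2<\cdots$ with $\{m_1,\dots,m_k\}\in\cals_\alpha$ for all $k$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
(1) Let $Y$ be free and minimal, and let $y\in Y$. The return time sets of $y$ are infinite, so we can choose $(a_k)$ as in Lemma~\ref{lem:schreier} with $a_ky\to y$. By that lemma and Corollary~\ref{cor:avoid}, there are a minimal distal extension $X$, a point $x$ above $y$ and a neighborhood $U$ of $x$ such that
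\begin{equation}\label{eq:miss}
a_\omega x\notin U\qquad\text{for all nonempty }\omega\in\cals_\alpha .
\end{equation}
By Lemma~\ref{lem:return}, the order of $X\to Y$ exceeds $\alpha$. So $X_\alpha\to Y$ has order exactly $\alpha$.

(2) Suppose that $G$ has an infinite minimal equicontinuous system. Its enveloping semigroup $Y$ is an infinite compact metrizable group in which the image of $G$ is dense. Replacing $G$ by this image, which does not change orders, we may assume that $G$ acts freely on $Y$. The system $X$ constructed in (1) is now distal. Apply Lemma~\ref{lem:return} with the one-point system as base. By \eqref{eq:miss}, the order of $X$ exceeds $\alpha$, and level $\alpha$ of its tower has order exactly $\alpha$.

Suppose instead that all minimal equicontinuous $G$-systems are finite, and let $X$ be minimal and distal. Then $X_1$ is finite. An equicontinuous extension of a finite system is an equicontinuous system, so $X_2=X_1$. Hence $X=X_1$ is finite.
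\end{proof}

\section{Return time sets of a single distal point}\label{sec:point}

A distal point may lie in a system that is far from distal. One might expect that, with this extra freedom, translates of IP-sets are the only sets its orbit cannot avoid. We now show that this is false. Here $G=\bbz$ acts through a homeomorphism $T$, and we write $FS$ in place of $FP$.

Partition $\bbn$ into an infinite set $L$ and infinite sets $I_b$, one for each $b\in L$. Call a finite set $\omega\subset\bbn$ \emph{admissible} if
\[
\omega=\{b_1\}\cup V_1\cup\{b_2\}\cup\dots\cup V_{k-1}\cup\{b_k\},
\]
where $k\ge1$, $b_j\in L$, $\emptyset\ne V_j\subset I_{b_j}$, and $\{b_1\}<V_1<\{b_2\}<\dots<V_{k-1}<\{b_k\}$. Put
\[
C=\Bigl\{\sum_{i\in\omega}2^i\colon\omega\text{ is admissible}\Bigr\}.
\]

\begin{lem}\label{lem:noIP}
No translate of $C$ is an IP-set.
\end{lem}

\begin{proof}
Suppose that $m+FS(n_i)\subset C$, with $FS(n_i)$ infinite. Since $C$ is bounded below, only finitely many $n_i$ are negative, and so infinitely many are positive. Choose $v,v'\in FS(n_i)$ such that the leading binary digits of $c=m+v$ and $c'=m+v'$ are in different positions $b$ and $b'$. Both positions belong to $L$.

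Fix $N$ with $2^N>c,c'$. Among the positive $n_i$ whose indices are not used in $v$ or $v'$, some nonempty finite sum $w$ is divisible by $2^N$. Then $c+w$ and $c'+w$ lie in $C$. In an admissible set, the element following $b\in L$ belongs to $I_b$. So the position of the lowest nonzero binary digit of $w$ belongs to both $I_b$ and $I_{b'}$. These sets are disjoint, a contradiction.
\end{proof}

\begin{lem}\label{lem:hit}
The set $C$ meets every return time set of every distal point.
\end{lem}

\begin{proof}
Let $x$ be distal and let $\varepsilon>0$. We choose recursively $\{b_1\}<V_1<\{b_2\}<V_2<\cdots$, with $b_j\in L$ and finite nonempty $V_j\subset I_{b_j}$, so that $v_j=\sum_{i\in V_j}2^i$ satisfies
\begin{equation}\label{eq:erase}
d(T^{n+v_j}x,T^nx)<\varepsilon\qquad\text{for }0\le n<2^{b_j+1}.
\end{equation}
To do so, first choose $b_j\in L$ above everything chosen so far. By continuity, \eqref{eq:erase} holds once $T^{v_j}x$ is close enough to $x$. The finite sums of the numbers $2^i$ with $i\in I_{b_j}$ and $i>b_j$ form an IP-set, so Theorem~\ref{thm:Fur} provides a suitable $V_j$.

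Now apply Theorem~\ref{thm:Fur} to the IP-set generated by the numbers $2^{b_j}+v_j$. There is a nonempty finite set $J$ such that $w=\sum_{j\in J}(2^{b_j}+v_j)$ satisfies $d(T^wx,x)<\varepsilon$. Let $j=\max J$ and $c=w-v_j$. Then $c\in C$ and $c<2^{b_j+1}$. By \eqref{eq:erase}, $d(T^cx,T^wx)<\varepsilon$, and so $d(T^cx,x)<2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $A=\bbz\setminus C$, so that $0\in A$. Every translate of $A$ is IP$^*$ by Lemma~\ref{lem:noIP}, and $A$ contains no return time set of a distal point by Lemma~\ref{lem:hit}. Put
\[
F_n=\bigcap_{a\in A,\ |a|\le n}(A-a).
\]
These sets decrease and are contained in $A$. They are IP$^*$, because IP$^*$-sets form a filter by Hindman's theorem. If $f\in F_n$, then $f+a\in A$ for all $a\in A$ with $|a|\le n$, and hence $f+F_m\subset F_n$ for $m=n+|f|$. So \eqref{eq:star} holds.
\end{proof}

Call a set an \emph{interpolation set for distal points} if it satisfies the definition in the introduction with only the point $x$, rather than the system $X$, required to be distal. Every scattered set of integers has this property, by Theorem~\ref{thm:main}. The set $C\cup\{0\}$ does not, by Lemma~\ref{lem:hit}, although none of its translates is an IP-set. We have not determined the exact condition in this case.

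\begin{question}
Which subsets of $\bbz$ are interpolation sets for distal points?
\end{question}

\end{document}
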